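# The dimension of weighted singular matrices and of divergent trajectories of diagonal flows

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine the Hausdorff and packing dimensions of the set of weighted singular $m\times n$ matrices, for all weights and all $(m,n)\ne(1,1)$. We also determine both dimensions, in the Riemannian metric, for the set of divergent trajectories of every diagonal flow on $\mathrm{SL}_d(\mathbb R)/\mathrm{SL}_d(\mathbb Z)$, $d\ge3$. The codimension is given by a formula of Kaplan–Yorke type. It does not change if the orbit must eventually stay in cusp neighbourhoods shrinking at any prescribed subexponential rate. We obtain the corresponding formula for partial escape of mass as well.

## 1. Introduction

Let $X=\mathrm{SL}_d(\mathbb R)/\mathrm{SL}_d(\mathbb Z)$ be the space of unimodular lattices, with a Riemannian metric. Let $\lambda_1(x)$ be the length of a shortest nonzero vector of $x$ in the supremum norm $|\cdot|$. After a conjugation and a rescaling of time, every nontrivial diagonal flow has the form
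$$g_t=\operatorname{diag}(e^{a_1t},\dots,e^{a_mt},e^{-b_1t},\dots,e^{-b_nt}),\qquad m+n=d,$$
$$a_1\ge\dots\ge a_m\ge0,\qquad b_1\ge\dots\ge b_n>0,\qquad \sum a_i=\sum b_j=1.$$

Fregoli and Zheng [FZ] studied, for regular flows and $d=3$, the dimension of the set of orbits that enter shrinking cusp neighbourhoods infinitely often. We treat every flow and every $d\ge 3$, and study the orbits that eventually stay in such neighbourhoods.

Throughout, $\psi$ is a positive function with $\psi(t)\to\infty$ and $\psi(t)=o(t)$, and $\kappa\in(0,1]$. Put
$$\mathrm{Div}=\{x:\lambda_1(g_tx)\to0\},\qquad \mathrm{Div}_\psi=\{x:\lambda_1(g_tx)\le e^{-\psi(t)}\text{ for all large }t\},$$
$$\mathrm{Esc}_\kappa=\Big\{x:\ \liminf_{T\to\infty}\tfrac1T\,\mathrm{Leb}\{t\in[0,T]:\lambda_1(g_tx)\le r\}\ge\kappa\ \text{ for all }r>0\Big\}.$$
Thus $\mathrm{Div}_\psi\subset\mathrm{Div}\subset\mathrm{Esc}_1$.

Let $M$ be the space of real $m\times n$ matrices. For $\theta\in M$ and $(p,q)\in\mathbb R^m\times\mathbb R^n$, put $u_\theta(p,q)=(p+\theta q,q)$. When all $a_i>0$, the matrix $\theta$ is called *$(a,b)$-singular* if, for every $\varepsilon>0$ and all large $Q$, the system
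$$|(\theta q+p)_i|\le(\varepsilon/Q)^{a_i},\qquad |q_j|\le Q^{b_j}$$
has an integer solution with $q\neq0$. By Dani's correspondence [Da], the set $\mathrm{Sing}(a,b)$ of such matrices equals $\{\theta:u_\theta\mathbb Z^d\in\mathrm{Div}\}$.

### Results

Put $\chi_{ij}=a_i+b_j$, and list these $mn$ numbers as $\chi^{(1)}\ge\chi^{(2)}\ge\cdots$. Let $r$ be the least index with $\chi^{(1)}+\dots+\chi^{(r)}\ge\kappa$. Define
$$s(\kappa)=r-1+\frac{\kappa-\chi^{(1)}-\dots-\chi^{(r-1)}}{\chi^{(r)}}
=\min\Big\{\sum s_{ij}:\ 0\le s_{ij}\le1,\ \sum\chi_{ij}s_{ij}=\kappa\Big\}.\tag{1}$$

**Theorem A.** *Let $m+n\ge3$ and let all weights be positive. Then*
$$\dim_H\mathrm{Sing}(a,b)=\dim_P\mathrm{Sing}(a,b)=mn-s(1).$$
*More generally, let $x\in X$. The set $\{\theta:u_\theta x\in E\}$ has Hausdorff and packing dimension $mn-s(1)$ for $E=\mathrm{Div}$ and $E=\mathrm{Div}_\psi$, and $mn-s(\kappa)$ for $E=\mathrm{Esc}_\kappa$.*

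**Theorem B.** *Let $d\ge3$ and let $g_t$ be any nontrivial diagonal flow. Then $\mathrm{Div}$ and $\mathrm{Div}_\psi$ have Hausdorff and packing dimension $d^2-1-s(1)$. The set $\mathrm{Esc}_\kappa$ has Hausdorff and packing dimension $d^2-1-s(\kappa)$.*

If $a_1+b_1\ge1$, or if the weights are equal, then $s(1)=1/(a_1+b_1)$. In general this simpler formula is false. For $a=b=(\frac25,\frac3{10},\frac3{10})$ the codimension is $9/7$, not $5/4$.

The injectivity radius at $x$ is $O(\lambda_1(x))$ and is bounded below on compact sets. So Theorem B also holds when $\mathrm{Div}_\psi$ is defined by the injectivity radius, the function used in [FZ]. For $d=3$ and exponents $\mu_1\ge\mu_2\ge\mu_3$, the dimension is $8-\max(\mu_1,-\mu_3)/(\mu_1-\mu_3)$.

### Previous results

*Equal weights.* The dimension $mn-\frac{mn}{m+n}$ is due to Cheung [Ch] and Cheung–Chevallier [CC] for vectors. For matrices, Kadyrov–Kleinbock–Lindenstrauss–Margulis [KKLM] proved the upper bound. Das–Fishman–Simmons–Urbański [DFSU] proved the lower bound and also treated partial escape.

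*Weighted vectors ($n=1$).* The Hausdorff dimension is $m-1/(1+a_1)$. Liao–Shi–Solan–Tamam [LSST] proved this for $m=2$. For general $m$ the lower bound is due to Kim–Park [KP] and the upper bound to Yang–Zhu (see [YZ] and the account in [Mi]). Mirzadeh [Mi] found the packing dimension and the escape spectra.

*Weighted matrices.* The problem is raised in [DFSU] and is described as wide open in [AG] and [GW]. The best bound I know is that of Aggarwal–Ghosh [AG]:
$$\dim_P\mathrm{Sing}(a,b)\le mn-\frac{\min(ma_m,nb_n)}{a_1+b_1}.$$

*General flows.* Guan–Shi [GS] showed that $\mathrm{Div}$ does not have full dimension. Solan [So] computed its dimension along the full expanding horospherical subgroup in a nonstandard metric adapted to the flow, and obtained bounds in the Riemannian metric. Mor [Mo] studied the related entropy in the cusp.

To my knowledge, exact Euclidean or Riemannian values were available only for equal weights or for $\min(m,n)=1$. Theorems A and B settle all remaining cases. The proofs use none of the dimension results above.

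### Method

For the upper bound we use a Margulis function, following [EMM, KKLM]. Ours is a sum of a multiplicative weight over the vectors of the lattice and of its dual. Poisson summation replaces the usual inequality between covolumes of sublattices, and this gives the sharp contraction rate for all weights.

For the lower bound we force cusp excursions by confining $\theta$ to thin slabs, and we use quantitative nondivergence to continue. Such a scheme appears for vectors in [Mi]. Two further ideas are needed here.

1. We keep control of a diagonal translate of the orbit, not of the orbit itself. This lets us distribute the cost of an excursion freely among the rows of $\theta$, and it lets consecutive excursions overlap.
2. Several slabs then constrain the same row at once. We keep them transversal, which moves the cost onto the fastest entries of that row.

## 2. Tools

Implied constants may depend on the weights. Write $\chi_*=\chi^{(r)}$, with $r$ as in (1). The entries $\chi_{1j}$ exceed $a_1$ and have sum greater than $1$. The entries $\chi_{i1}$ with $a_i>0$ exceed $b_1$ and have sum greater than $1$. Together with (1), this gives
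$$\chi_*>\max(a_1,b_1),\qquad \kappa-\sum_{i,j}(\chi_{ij}-\chi_*)_+=\chi_*\,s(\kappa).\tag{2}$$

We use two standard facts about symmetric convex bodies $W,W'$. The constants depend only on the dimension.

**(C1)** $W$ is covered by $\ll \operatorname{vol}W/\operatorname{vol}(W\cap W')$ translates of $W'$.

**(C2)** If $\ell$ is a nonzero linear form, then
$$\frac{\operatorname{vol}(W\cap\{|\ell|\le\varepsilon\})}{\operatorname{vol}W}\asymp\min\Big(1,\frac{\varepsilon}{\max_W|\ell|}\Big).$$

The first follows by a packing argument, and the second from Brunn's concavity theorem.

We also need quantitative nondivergence [KM], in the following form.

**(ND)** *Let $W\subset\mathbb R^N$ be a symmetric convex body, and let $h:\mathbb R^N\to\mathrm{SL}_d(\mathbb R)$ be a polynomial map of degree at most $2$. Suppose that $\sup_{\xi\in W}|h(\xi)w|\ge c_0|w|$ for all $w$ in all exterior powers of $\mathbb R^d$. Then, for every $x\in X$, we have $\lambda_1(h(\xi)x)\ge c\,\lambda_1(x)$ on at least half of $W$ by volume. Here $c>0$ depends only on $c_0$, $N$ and $d$.*

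Indeed, [Kl, Theorem 2.2] gives the following for a ball $B$ and $0<\rho\le1$. If $\sup_B\operatorname{covol}(h(\xi)\Lambda)\ge\rho^{\operatorname{rank}\Lambda}$ for all nonzero subgroups $\Lambda\subset x$, then $\lambda_1(h(\xi)x)<\varepsilon\rho$ on a proportion $O(\varepsilon^\alpha)$ of $B$. The exponent $\alpha>0$ and the implied constant depend only on $N$ and $d$. By Minkowski's theorem we may take $\rho\asymp\lambda_1(x)$. By John's theorem, after a linear change of variables, $W$ lies in a ball of comparable volume. This proves (ND).

## 3. The upper bounds

Write vectors of $x$ as $v=(p,q)$ and vectors of the dual lattice $x^*$ as $w=(y,z)$, both in $\mathbb R^m\times\mathbb R^n$. Define
$$\varphi(p,q)=\prod_{i=1}^m\frac1{\max(|p_i|,|q|)},\qquad \Omega=\{|q|\le1,\ |p|\le1+2d|q|\},$$
$$\varphi^*(y,z)=\prod_{j=1}^n\frac1{\max(|z_j|,|y|)},\qquad \Omega^*=\{|y|\le1,\ |z|\le1+2d|y|\},$$
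$$F(x)=\sum_{0\ne v\in x\cap\Omega}\varphi(v),\qquad F^*(x)=\sum_{0\neq w\in x^*\cap\Omega^*}\varphi^*(w),\qquad f=F+F^*.$$
The function $f$ takes values in $[0,\infty]$, and $f(x)\ge\lambda_1(x)^{-1}$.

**Proposition 1.** *Let $\theta$ be uniformly distributed in $[-1,1]^{mn}$. For all large $L$ and all $x\in X$,*
$$\mathbb E\,f(g_Lu_\theta x)\ll L^d\big(1+e^{-L}f(x)\big).$$

*Proof.* Assume $L\ge1$ and $e^{-b_nL}\le\frac12$. Let $v=(p,q)\neq0$ and $v'=(p',q')=g_Lu_\theta v$. Write $\theta_i$ for the $i$-th row of $\theta$. Then
$$\max(|p_i'|,|q'|)\ge e^{a_iL}\max\big(|p_i+\theta_i\cdot q|,\ e^{-2L}|q|\big).$$
If $|p_i|\ge2n|q|$, the last maximum is at least $|p_i|/2$. Otherwise $p_i+\theta_i\cdot q$ has density $O(1/|q|)$ and lies in $[-3n|q|,3n|q|]$. In that case the reciprocal of the last maximum has mean $O(L/|q|)$. The rows are independent and $\sum a_i=1$, so
$$\mathbb E\,\varphi(v')\ll L^me^{-L}\varphi(v).\tag{3}$$

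Suppose that $v'\in\Omega$ for some $\theta$. Then $|q_j|\le e^{b_jL}$ for all $j$, and
$$|p|\le1+2d|q'|+n|q|\le1+2d|q|.$$
If $|q|\le1$, then $v\in\Omega$. The sum of $\varphi$ over these vectors of $x$ is at most $F(x)$.

Otherwise $e^{h-1}<|q|\le e^h$ for an integer $1\le h\le L+1$. Then $\varphi(v)\ll e^{-mh}$, and $v$ lies in the box
$$R_h=\{|p|\le3de^h,\ |q_j|\le\rho_j\text{ for all }j\},\qquad\rho_j=\min(e^h,e^{b_jL})\ge1.$$
Fix a nonnegative Schwartz function that is at least $1$ on $[-1,1]^d$ and whose Fourier transform is supported in $[-1,1]^d$. Rescale it to $R_h$ and apply Poisson summation. This gives
$$\#(x\cap R_h)\ll e^{mh}\Big(\prod_j\rho_j\Big)\,\#\{(y,z)\in x^*:|y|\le e^{-h},\ |z_j|\le\rho_j^{-1}\text{ for all }j\}.$$
Each nonzero $w$ counted on the right lies in $\Omega^*$. Since $e^{-h}\le\rho_j^{-1}$, it satisfies $\varphi^*(w)\ge\prod\rho_j$. For $w=0$ we use $\prod\rho_j\le e^L$. Hence the sum of $\varphi(v)$ over the vectors with a given $h$ is $\ll e^L+F^*(x)$.

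Summing (3), we obtain
$$\mathbb E\,F(g_Lu_\theta x)\ll L^{m+1}\big(1+e^{-L}f(x)\big).$$

On the dual lattice the action is $y_i'=e^{-a_iL}y_i$ and $z_j'=e^{b_jL}(z-\theta^Ty)_j$. If $(y',z')\in\Omega^*$, then $|y_i|\le e^{a_iL}$ and
$$|z|\le\tfrac12(1+2d|y|)+m|y|\le1+2d|y|.$$
So the same argument bounds $\mathbb E F^*$, with the roles of $(a,m)$ and $(b,n)$ exchanged. ∎

Let $E_T(\kappa,r)$ be the set of $x$ with $\mathrm{Leb}\{t\in[0,T]:\lambda_1(g_tx)\le r\}\ge\kappa T$.

**Corollary 2.** *For every $\varepsilon>0$ there is $r>0$ such that, for all $x$, $\kappa$ and $T\ge1$,*
$$\mathrm{Leb}\{\theta\in[-\tfrac12,\tfrac12]^{mn}:u_\theta x\in E_T(\kappa,r)\}\ll_\varepsilon(1+f(x))\,e^{-(\kappa-\varepsilon)T}.$$
*The Haar measure of $E_T(\kappa,r)$ is $\ll_\varepsilon e^{-(\kappa-\varepsilon)T}$.*

*Proof.* We may assume $f(x)<\infty$. Let $x_0=x$ and $x_{k+1}=g_Lu_{\theta^{(k)}}x_k$, where the $\theta^{(k)}$ are independent and uniform in $[-1,1]^{mn}$. Put $V=e^L+f$. By Proposition 1 there is a constant $C$ such that
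$$\mathbb E\big(V(x_{k+1})\mid x_k\big)\le\begin{cases}CL^de^{-L}V(x_k)&\text{if }\lambda_1(x_k)\le e^{-2L},\\ CL^dV(x_k)&\text{always.}\end{cases}$$
Let $N_k$ be the number of $l<k$ with $\lambda_1(x_l)\le e^{-2L}$. Then $(CL^d)^{-k}e^{LN_k}V(x_k)$ is a supermartingale. Hence
$$\mathbb P(LN_k\ge\kappa T)\le V(x)(CL^d)^ke^{-\kappa T}.$$
Take $k=\lceil T/L\rceil$, and fix $L$ so large that $CL^d\le e^{\varepsilon L}$ and $e^{-b_nL}\le\frac13$.

Define $\Theta_{ij}=\sum_{l\ge0}e^{-\chi_{ij}lL}\theta^{(l)}_{ij}$. The matrix $\Theta$ is the sum of $\theta^{(0)}$ and an independent matrix with entries in $[-\frac12,\frac12]$. So it has constant density $2^{-mn}$ on $[-\frac12,\frac12]^{mn}$. Moreover $g_{lL}u_\Theta x=u_\xi x_l$ with $|\xi|\le2$.

Consequently, if $r$ is small in terms of $L$, then $u_\Theta x\in E_T(\kappa,r)$ implies $LN_k\ge\kappa T$. This proves the first claim.

The functions $\varphi 1_\Omega$ and $\varphi^*1_{\Omega^*}$ are integrable, so $f\in L^1(X)$ by Siegel's mean value theorem. Integrating the first claim over $x$ gives the second. ∎

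*Proof of the upper bounds in Theorems A and B.* It suffices to bound the packing dimension for $\mathrm{Esc}_\kappa$. Fix a small $\varepsilon>0$, take $r$ from Corollary 2, and let $r'=r/d$.

**In $M$.** Here all weights are positive. The value $f(x)$ can be infinite only if $x$ has a nonzero vector $(p,0)$, or $x^*$ has a nonzero vector $(0,z)$, of length at most $1$. These vectors are fixed by all $u_\theta$ and expanded by the flow. Replacing $x$ by $g_{t}x$ for a large $t$ changes $\theta$ linearly. So we may assume that $f(u_\theta x)<\infty$ for all $\theta$, and we may work in one unit cube.

Partition the cube into boxes with sides $\asymp e^{-\chi_{ij}T}$ and at most $e^{-\chi_{ij}T}$. If one point of a box satisfies $u_\theta x\in E_T(\kappa-\varepsilon,r')$, then all its points satisfy $u_\theta x\in E_T(\kappa-\varepsilon,r)$. Let $\mathcal A$ be the list of the $\chi_{ij}$. By Corollary 2, the number of such boxes is
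$$\ll\exp\Big(T\Big(\sum_{\alpha\in\mathcal A}\alpha-\kappa+2\varepsilon\Big)\Big).\tag{4}$$

**In $X$.** Let $\mathcal A$ be the list of the positive parts of the $d^2-1$ exponents of $\mathrm{Ad}(g_t)$. Work in a compact set. Take a small symmetric neighbourhood $O$ of the identity, and put $O_T=\bigcap_{0\le t\le T}g_{-t}Og_t$. In matrix coordinates, both $O_T$ and $O_T^2$ are comparable to a box with sides $e^{-\alpha T}$, $\alpha\in\mathcal A$.

Choose a maximal disjoint family of sets $O_Tx$, with $x$ in the compact set and in $E_T(\kappa-\varepsilon,r')$. These sets lie in $E_T(\kappa-\varepsilon,r)$, so their number satisfies (4). The sets $O_T^2x$ form a cover.

**Conclusion.** In both cases each box is covered by $\ll\exp(T\sum_{\mathcal A}(\chi_*-\alpha)_+)$ balls of radius $e^{-\chi_*T}$. The members of $\mathcal A$ other than the $\chi_{ij}$ are at most $\max(a_1,b_1)<\chi_*$. Using (2) and the identity $\alpha+(\chi_*-\alpha)_+=\chi_*+(\alpha-\chi_*)_+$, we find that the total number of balls is
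$$\ll\exp\big(\chi_*T(\#\mathcal A-s(\kappa))+2\varepsilon T\big).$$
Now $\mathrm{Esc}_\kappa\subset\bigcup_{T_0\in\mathbb N}\bigcap_{T\ge T_0}E_T(\kappa-\varepsilon,r')$. So the set under consideration is a countable union of sets of upper box dimension at most $\#\mathcal A-s(\kappa)+2\varepsilon/\chi_*$. Let $\varepsilon\to0$. ∎

## 4. The construction

**Proposition 3.** *Let $s_{ij}\in[0,1]$ and $\delta_i=\sum_j\chi_{ij}s_{ij}$, with $\sum\delta_i=\kappa$. Assume:*

- **(H1)** *$\delta_i<1$ for all $i$, and $(\delta_1,\dots,\delta_m)\ne(a_1,\dots,a_m)$;*
- **(H2)** *$\delta_i=0$ whenever $a_i=0$.*

*Let $E=\mathrm{Div}_\psi$ if $\kappa=1$, and $E=\mathrm{Esc}_\kappa$ otherwise. Then, for every $x\in X$,*
$$\dim_H\{\theta:u_\theta x\in E\}\ge mn-\sum s_{ij}.$$

The number $\delta_i$ is the share of the cost of each excursion that is charged to row $i$.

### 4.1. Scales

Fix $\eta>0$, small in terms of the weights and the $\delta_i$. Put $\gamma_i=\delta_i+\eta<1$. The constants in $O(\eta)$ depend only on the weights. The letters $c$ and $K$ denote positive constants that do not depend on the level $k$ or on the choices made in the construction. They may change from line to line.

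Choose an increasing concave function $\Psi$ on $[0,\infty)$ with $\Psi(t)\ge t^{2/3}$, $\Psi(t)=o(t)$ and $\psi=o(\Psi)$. For a large constant $L$, independent of $x$, define
$$t_0=0,\qquad L_k=L+\Psi(t_k),\qquad t_{k+1}=t_k+L_k.$$
By concavity, $L_{k+1}-L_k\le\Psi(L_k)$. Also $t_k\gg k^3$, so $L_k\gg k^2$. Thus
$$L_k\le L_{k+1}\le(1+\eta)L_k,\qquad k=o(L_k),\qquad L_k=o(t_k).$$
For $k<0$, put $L_k=L_0$ and $t_k=kL_0$.

We follow the orbit along the shifted diagonal matrices
$$A_k=\operatorname{diag}\big((e^{\alpha_{ik}})_i,\ (e^{-b_jt_k})_j\big),\qquad\alpha_{ik}=a_it_k+(\kappa a_i-\delta_i)(L_k-L_0).$$
They have determinant $1$, and $A_0$ is the identity. Moreover
$$|\alpha_{i,k+1}-\alpha_{ik}-a_iL_k|\le\eta L_k.$$
We have $A_ku_\xi A_k^{-1}=u_{D_k\xi}$, where $(D_k\xi)_{ij}=e^{\alpha_{ik}+b_jt_k}\xi_{ij}$. Passing from $D_k$ to $D_{k+1}$ multiplies the $(i,j)$ entry by at least $e^{(\chi_{ij}-\eta)L_k}\ge e^{b_nL_k/2}$.

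### 4.2. Transversal slabs

Let $\bar q_k=(1,z,\dots,z^{n-1})$, where $z\in\{1,\dots,n\}$ and $z\equiv k\pmod n$. Consider the matrix whose rows are $n$ consecutive vectors $\bar q_k$. Each of its minors is a generalized Vandermonde determinant with distinct positive nodes, so it is nonzero.

Fix $\varepsilon_0>0$ such that these minors stay bounded away from zero when each $\bar q_k$ is replaced by a vector $q_k$ with $|q_k-\bar q_k|\le\varepsilon_0$. Call such vectors $q_k$ *admissible*. For $k\le0$ we take $q_k=\bar q_k$.

Given admissible vectors, define the following subsets of $M$:
$$C_k=D_k^{-1}[-1,1]^{mn},\qquad S_k=\{\xi:|(D_k\xi)_i\cdot q_k|\le e^{-\gamma_iL_k}\text{ for all }i\},$$
$$P_k=C_k\cap S_1\cap\dots\cap S_k,\qquad Q_{k+1}=P_k\cap C_{k+1}.$$
Thus $P_0=C_0$ and $P_{k+1}=Q_{k+1}\cap S_{k+1}$. Each $P_k$ and $Q_k$ is a product, over the rows, of symmetric convex bodies in $\mathbb R^n$. Since the factors in $D_l$ and the numbers $L_l$ are nondecreasing in $l$,
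$$|(D_k\xi)_i|\le ce^{-\gamma_iL_k}\text{ for all }i\quad\Longrightarrow\quad\xi\in P_k.\tag{5}$$

**Lemma 4.** *Let $k\ge0$.*

(i) *There is an upper triangular unipotent $n\times n$ matrix $N$, with entries $O(1)$, such that $D_kP_k$ contains $ZN$ for every $Z\in M$ satisfying*
$$|Z_{ij}|\le\sigma_{ij}:=\exp\Big(-\Big(\big(\delta_i-\textstyle\sum_{j'>j}\chi_{ij'}\big)_++O(\eta)\Big)L_k\Big).$$

(ii) *For every $i$, every $1\le r\le n$ and every admissible $q_{k+1}$, there is $\xi\in Q_{k+1}$, supported on the entries $(i,1),\dots,(i,r)$, with*
$$|(D_{k+1}\xi)_i\cdot q_{k+1}|\gg\min\big(1,\ e^{(\chi_{i1}+\dots+\chi_{ir}-\delta_i-O(\eta))L_k}\big).$$

*Proof.* Consider the array $(q_{l,j}e^{b_jt_l})_{l,j}$. Its minor with rows $l,l-1,\dots,l-r+1$ and columns $j_1<\dots<j_r$ has absolute value
$$\asymp\exp\Big(\sum_{h=1}^rb_{j_h}t_{l+1-h}\Big).\tag{6}$$
To see this, expand the determinant. By the rearrangement inequality, (6) is the largest exponential that occurs. It occurs exactly for the permutations that preserve the blocks of equal $b_{j_h}$. Its coefficient is therefore, up to sign, a product of minors of $(q_{l,j})$, and is bounded away from zero. All other terms are smaller by a factor $O(e^{-cL})$.

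Fix $J=\{j_1<\dots<j_r\}$. Let $\nu\in\mathbb R^n$ be supported on $J$, with entries the signed maximal minors of the subarray with rows $k-r+2,\dots,k$ and columns $J$. If $r=1$, this is a coordinate vector. Write $\nu(l)=(e^{b_jt_l}\nu_j)_j$. Then
$$\nu(l)\cdot q_l=0\qquad(k-r+2\le l\le k).\tag{7}$$
By (6),
$$|\nu(k)_{j_1}|\asymp H:=\exp\Big(b_{j_1}t_k+\sum_{h=2}^rb_{j_h}t_{k+2-h}\Big),\qquad|\nu(k+1)\cdot q_{k+1}|\asymp He^{b_{j_1}L_k}.$$
Each coordinate of $\nu(l)$ is a sum of terms, with bounded coefficients, whose exponents pair the numbers $b_{j_h}$ with the times $t_l,t_k,\dots,t_{k-r+2}$ in some order. Normalize $\nu$ so that $\nu(k)_{j_1}=1$. The rearrangement inequality then gives
$$|\nu(k)|\ll1,\qquad|\nu(k-r+1)|\ll\exp\Big(-\sum_{h=2}^rb_{j_h}L_{k+1-h}\Big),\tag{8}$$
$$|\nu(k+1)|\ll e^{b_{j_1}L_k}\ll|\nu(k+1)\cdot q_{k+1}|.\tag{9}$$

Let $\xi$ have $i$-th row $\sigma e^{-\alpha_{ik}}\nu$, where $\sigma>0$, and all other rows zero. Then $(D_k\xi)_i=\sigma\nu(k)$. By (7), $\xi$ satisfies the slab conditions with $k-r+2\le l\le k$. For $l\le k-r+1$, (8) gives
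$$|D_l\xi|\le|D_{k-r+1}\xi|\ll\sigma\exp\Big(-\Big(\sum_{h=2}^r\chi_{ij_h}-O(\eta)\Big)L_k\Big).$$
Since $L_l\le L_k$, it follows that $\xi\in P_k$ whenever
$$\sigma\le c\min\Big(1,\ \exp\Big(\Big(\sum_{h=2}^r\chi_{ij_h}-\delta_i-O(\eta)\Big)L_k\Big)\Big).\tag{10}$$

For (i), let the $j$-th row of $N$ be the vector $\nu(k)$ belonging to $J=\{j,\dots,n\}$. This vector does not depend on $i$. Now use (10) and convexity. Constant factors are absorbed into $e^{-\eta L_k}$.

For (ii), take $J=\{1,\dots,r\}$. Let $\sigma$ be the smaller of the bound in (10) and $c\exp(\alpha_{ik}-\alpha_{i,k+1}-b_1L_k)$. By (9), $\xi$ lies in $C_{k+1}$ and satisfies the stated lower bound. ∎

### 4.3. Expansion

The bodies $P_k$ are exponentially thin. The next lemma shows that they are still large enough for nondivergence.

**Lemma 5.** *For every $w$ in every exterior power of $\mathbb R^d$,*
$$\sup_{\xi\in P_k}|A_{k+1}u_\xi A_k^{-1}w|\gg|w|.$$

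*Proof.* Put $G=A_{k+1}A_k^{-1}$ and $\hat N=\operatorname{diag}(I_m,N)$, with $N$ from Lemma 4(i). Then $u_{ZN}=\hat N^{-1}u_Z\hat N$. Since $N$ is upper triangular and the $b_j$ are nonincreasing, the matrices $\hat N^{\pm1}$ and $G\hat N^{\pm1}G^{-1}$ are bounded. So it suffices to prove
$$\sup_{|Z_{ij}|\le\sigma_{ij}}|Gu_Zw|\gg|w|.\tag{11}$$

Index the coordinates of $w$ by pairs $(I,J)$ with $I\subset\{1,\dots,m\}$ and $J\subset\{1,\dots,n\}$. Choose a pair with $|w_{I,J}|=|w|$. Write $a_I=\sum_{i\in I}a_i$, and define $b_J$ and $\delta_I$ in the same way.

If $I^c=\emptyset$, then $G$ multiplies this coordinate by $e^{(1-b_J)L_k}\ge1$. If $J=\emptyset$, the factor is $\prod_{i\in I}e^{\alpha_{i,k+1}-\alpha_{ik}}$, which is at least $1$ by (H2). In both cases $Z=0$ gives (11). Assume from now on that $m'=\#I^c\ge1$ and $n'=\#J\ge1$.

Put
$$\delta_{ij}=\min\Big(\chi_{ij},\ \big(\delta_i-\textstyle\sum_{j'>j}\chi_{ij'}\big)_+\Big),$$
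so that $\sum_j\delta_{ij}=\delta_i$. A *matching* is a subset $\pi\subset I^c\times J$ with at most one element in each row and each column. Its *value* is
$$v(\pi)=a_I-b_J+\sum_{(i,j)\in\pi}(\chi_{ij}-\delta_{ij}).$$

We claim that the supremum in (11) is $\gg e^{(v(\pi)-O(\eta))L_k}|w|$. Pairs with $\delta_{ij}=\chi_{ij}$ can be deleted from $\pi$ without changing its value. For the remaining pairs, $\sigma_{ij}=e^{-(\delta_{ij}+O(\eta))L_k}$.

Consider the coordinate of $u_Zw$ obtained by adding the rows of $\pi$ to $I$ and removing the columns of $\pi$ from $J$. It is a polynomial in $Z$ in which the monomial $\prod_\pi Z_{ij}$ has coefficient $\pm w_{I,J}$. Its supremum on the box is therefore $\gg|w|\prod_\pi\sigma_{ij}$. The matrix $G$ multiplies this coordinate by $\exp((a_I-b_J+\sum_\pi\chi_{ij}+O(\eta))L_k)$. This proves the claim.

As $\eta$ is small, it remains to find a matching of positive value. A uniformly random matching of maximal size contains each pair with probability $1/\max(m',n')$. Its mean value is at least
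$$a_I-b_J+\frac{n'(1-a_I)+m'b_J-\delta_{I^c}}{\max(m',n')}\ \ge\ \frac{\min(m',n')-\delta_{I^c}}{\max(m',n')}.$$
This is positive if $\min(m',n')\ge2$. By (H1), it is also positive if $m'=1$.

In the remaining case $n'=1$ and $m'\ge2$. The matching that uses row $i$ has value at least $a_I+a_i-\delta_i$, and
$$\sum_{i\in I^c}(a_I+a_i-\delta_i)=(m'-1)a_I+1-\delta_{I^c}\ge0.$$
If no term on the left were positive, we would have $a_I=0$, $\delta_{I^c}=1$, and $\delta_i=a_i$ on $I^c$. Then $\delta_i=a_i$ for all $i$, contrary to (H1). ∎

### 4.4. The tree

A node of level $k$ consists of a matrix $\theta_k$ and admissible vectors $q_1,\dots,q_k$. These determine $P_k$ and $Q_{k+1}$. We shall arrange that the lattice $x_k=A_ku_{\theta_k}x$ satisfies
$$\lambda_1(x_k)\ge c^k\lambda_1(x),\qquad(0,R_kq_k)\in x_k\ \text{ with }\ 1\le R_k\ll_x K^k\quad(k\ge1).\tag{12}$$
The root is $\theta_0=0$.

Consider a node of level $k$. By Lemma 5 and (ND), at least half of the $\xi\in P_k$ satisfy
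$$\lambda_1(A_{k+1}u_{\theta_k+\xi}x)\gg\lambda_1(x_k).$$
Choose a maximal set $\Xi$ of such points for which no difference of distinct points lies in $C_{k+1}$. The sets $\xi+2Q_{k+1}$, $\xi\in\Xi$, then cover half of $P_k$. Hence
$$\#\Xi\gg\operatorname{vol}P_k/\operatorname{vol}Q_{k+1}.\tag{13}$$

Each $\xi\in\Xi$ gives one child, as follows. Let $y=A_{k+1}u_{\theta_k+\xi}x$. By Minkowski's second theorem, $y$ has covering radius $\ll\lambda_1(x_k)^{1-d}$. Fix a small constant $\varepsilon_1\le\varepsilon_0$, and let $R_{k+1}$ be a large constant multiple of $\lambda_1(x_k)^{1-d}$. Then $y$ contains a vector $R_{k+1}(p,q_{k+1})$ with
$$|p|\le\varepsilon_1,\qquad|q_{k+1}-\bar q_{k+1}|\le\varepsilon_1.$$

Since $\sum_j\chi_{ij}\ge1>\delta_i$, the bound in Lemma 4(ii) with $r=n$ is $\gg1$. If $\varepsilon_1$ is small enough, we can therefore choose, row by row, a matrix $\zeta\in Q_{k+1}$ with $(D_{k+1}\zeta)q_{k+1}=-p$. Define the child by $q_{k+1}$ and
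$$\theta_{k+1}=\theta_k+\xi+\zeta.$$
Then $x_{k+1}=u_{D_{k+1}\zeta}\,y$ and $|D_{k+1}\zeta|\le1$. So (12) holds at level $k+1$.

Along a branch we have $\theta_{l+1}-\theta_l\in2P_l$. For $l\ge k$,
$$P_l\subset P_k\cap C_l,\qquad C_l\subset e^{-b_n(l-k)L_k/2}C_k,\qquad C_k\subset Ke^{L_k}P_k,$$
where the last inclusion follows from (5). Hence $P_l\subset K2^{-(l-k)}P_k$. So each branch has a limit $\theta$, and
$$\theta-\theta_k\in KP_k\quad\text{for all }k.\tag{14}$$

### 4.5. Every limit satisfies $u_\theta x\in E$

By (12) and (14), the lattice $A_ku_\theta x$ contains a nonzero vector $(p,q)$ with
$$|p_i|\ll R_ke^{-\gamma_iL_k},\qquad|q|\ll R_k.\tag{15}$$
Recall that $R_k=e^{o(L_k)}$. Apply $g_{t_k+\tau}A_k^{-1}$ with $\tau\ge0$. We get a nonzero vector $(p',q')\in g_{t_k+\tau}u_\theta x$ with
$$|p_i'|\le e^{a_i(\tau-\kappa L_k)-\eta L_k+o(L_k)},\qquad|q'|\le e^{-b_n\tau+o(L_k)}.$$
Since $\psi=o(\Psi)$, it follows that, for large $k$,
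$$\lambda_1(g_tu_\theta x)\le e^{-b_n\eta L_k/8}\le e^{-\psi(t)}\qquad\text{for }t\in\big[t_k+\tfrac\eta4L_k,\ t_k+(\kappa+\tfrac\eta2)L_k\big].$$
If $\kappa=1$, consecutive intervals overlap, so $u_\theta x\in\mathrm{Div}_\psi$. If $\kappa<1$, their union has lower density at least $\kappa$, so $u_\theta x\in\mathrm{Esc}_\kappa$.

### 4.6. The mass of a cube

Choose a random branch by picking a child uniformly at each step. Let $\mu$ be the law of its limit. Let $B=[-e^{-T},e^{-T}]^{mn}$ with $T$ large, and let $B'$ be any translate of $B$. For a symmetric convex body $W$, put
$$\beta(W)=\operatorname{vol}(B\cap W)/\operatorname{vol}W.$$

Call a node *active* if some branch through it has its limit in $B'$. Suppose that $\xi,\xi'\in\Xi$ give active children of the same node of level $k$, with limits $\theta,\theta'\in B'$. By (14) at levels $k$ and $k+1$,
$$\theta-\theta'\in K(B\cap P_k),\qquad\xi-\xi'\in\theta-\theta'+KC_{k+1}.\tag{16}$$
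By (C1) and the separation of $\Xi$, the number of active children is $\ll\operatorname{vol}(B\cap P_k)/\operatorname{vol}(B\cap Q_{k+1})$. By (13), their proportion among all children is $\ll\beta(P_k)/\beta(Q_{k+1})$.

The conditional probability of ending in $B'$, given a node, is at most this proportion times the largest such probability for a child. Let $k_*$ be the least index with $C_{k_*}\subset B$. Then $t_{k_*+1}=O(T)$ and $k_*=o(T)$. Also $\beta(P_0)=e^{-mnT}$ and $\beta(P_{k_*})=1$. By induction,
$$\mu(B')\le K^{k_*}\max_{\text{branches}}\prod_{k=0}^{k_*-1}\frac{\beta(P_k)}{\beta(Q_{k+1})}
=e^{-mnT+o(T)}\max_{\text{branches}}\prod_{k=1}^{k_*}\frac{\beta(P_k)}{\beta(Q_k)}.\tag{17}$$

The ratio $\beta(P_k)/\beta(Q_k)$ is the proportion of $B\cap Q_k$ lying in $S_k$, divided by the proportion of $Q_k$ lying in $S_k$. Both proportions factor over the rows. Let $w_{ik}$ be the maximum of $|(D_k\xi)_i\cdot q_k|$ on $B\cap Q_k$. The maximum on $Q_k$ is $O(1)$. So (C2) gives
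$$\frac{\beta(P_k)}{\beta(Q_k)}\ll\prod_i\min\big(e^{\gamma_iL_k},\,w_{ik}^{-1}\big).$$

The set $J_{ik}=\{j:\alpha_{ik}+b_jt_k\ge T\}$ is an initial segment of $\{1,\dots,n\}$. Every element of $C_k$ supported on $\{i\}\times J_{ik}$ lies in $B$. If $J_{ik}$ is nonempty, Lemma 4(ii) therefore bounds $w_{ik}$ from below. If it is empty, we use the first term of the minimum. In both cases
$$\min\big(e^{\gamma_iL_k},w_{ik}^{-1}\big)\ll\exp\Big(\Big(\big(\delta_i-\textstyle\sum_{j\in J_{ik}}\chi_{ij}\big)_++O(\eta)\Big)L_k\Big).$$
Since $0\le s_{ij}\le1$,
$$\Big(\delta_i-\sum_{j\in J_{ik}}\chi_{ij}\Big)_+\le\sum_{j\notin J_{ik}}\chi_{ij}s_{ij}.$$

Finally, $\alpha_{ik}+b_jt_k=\chi_{ij}t_k+o(t_k)$ and $L_k=o(t_k)$. Hence the sum of $L_k$ over those $k\ge1$ with $j\notin J_{ik}$ is at most $T/\chi_{ij}+o(T)$. Substituting in (17), we get
$$\mu(B')\le\exp\Big(-T\Big(mn-\sum s_{ij}-O(\eta)-o(1)\Big)\Big),$$
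uniformly in $B'$. The mass distribution principle, followed by $\eta\to0$, proves Proposition 3. ∎

## 5. The lower bounds

### 5.1. Choice of parameters

Let $(s_{ij})$ be a minimizer in (1). It is supported on entries with $\chi_{ij}\ge\chi_*>b_1$, so (H2) holds. If $\kappa<1$, then (H1) holds as well.

Suppose that $\kappa=1$ and that at least two of the $a_i$ are positive. Consider the arrays that satisfy the constraints in (1) and are supported on the rows with $a_i>0$. They form a convex set. Since $\sum_j\chi_{ij}\ge1$, every probability vector on these rows occurs as $(\delta_i)$.

Choose such an array whose vector $(\delta_i)$ is positive on all these rows and differs from $(a_i)$. Convex combinations of it with the minimizer give arrays that satisfy (H1) and (H2), with $\sum s_{ij}$ arbitrarily close to $s(1)$.

In all these cases, Proposition 3 gives
$$\dim_H\{\theta:u_\theta x\in E\}\ge mn-s(\kappa)\qquad\text{for every }x\in X.\tag{18}$$

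Let $P^-\subset\mathrm{SL}_d(\mathbb R)$ be the block lower triangular group. The map $(\theta,g)\mapsto u_\theta g\mathbb Z^d$ is a local diffeomorphism $M\times P^-\to X$. The slicing inequality [Fe, 2.10.25] implies that a subset of $M\times P^-$ all of whose $M$-fibres have Hausdorff dimension at least $D$ has Hausdorff dimension at least $D+\dim P^-$. Hence (18) gives $\dim_HE\ge d^2-1-s(\kappa)$.

Next suppose that $\kappa=1$, that only one $a_i$ is positive, and that $n\ge2$. The map $x\mapsto x^*$, followed by a permutation of coordinates, is a diffeomorphism of $X$ that changes the signs of the exponents of the flow. In the setting of Theorem A it replaces $\theta$ by $-\theta^T$. By Minkowski's theorem, $\lambda_1(x)\ll\lambda_1(x^*)^{1/(d-1)}$. So this case follows from the previous one, applied with $d\psi$ in place of $\psi$.

This proves Theorem A. It also proves Theorem B, except when $\kappa=1$ and $g_t=\operatorname{diag}(e^t,1,\dots,1,e^{-t})$.

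### 5.2. The remaining flow

Here $n=1$, $m\ge2$, $a=(1,0,\dots,0)$ and $s(1)=\frac12$. Fix a small $\varepsilon>0$. Take $s_{11}=(1-\varepsilon)/2$, $s_{21}=\varepsilon$, and all other $s_{i1}=0$. Then $(\delta_i)=(1-\varepsilon,\varepsilon,0,\dots,0)$. Take $\eta$ much smaller than $\varepsilon$.

Condition (H1) holds, but (H2) fails. We used (H2) only in Lemma 5, in the case $J=\emptyset$, and that case remains valid when $1\in I$. We repair the case $1\notin I$ with an extra perturbation taken from a set of small dimension.

**The perturbation.** For $\omega=(\omega_2,\dots,\omega_m)$, let $h_\omega$ be the map that adds $\sum_{i\ge2}\omega_ip_i$ to $p_1$. It acts on $\mathbb R^d$ and on $M=\mathbb R^m$, and $h_\omega u_\xi=u_{h_\omega\xi}h_\omega$. We have $A_kh_\omega A_k^{-1}=h_{\omega(k)}$, where $\omega(k)_i=e^{\alpha_{1k}-\alpha_{ik}}\omega_i$. These coordinates grow by a factor $e^{(1+O(\eta))L_k}$ from level $k$ to level $k+1$. Put
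$$W_k=\{\omega:|\omega(k)|\le e^{-\gamma_1L_k}\},\qquad \mathcal Z_k=\{\omega\in W_k:\omega(k+1)\in\mathbb Z^{m-1}\}.$$
Then $W_{k+1}\subset\frac12W_k$, $\operatorname{diam}W_k=e^{-t_k+o(t_k)}$, and $\#\mathcal Z_k\le e^{O(\varepsilon)L_k}$. So the compact set $\mathcal Z=\sum_{k\ge0}\mathcal Z_k$ has upper box dimension $O(\varepsilon)$. It does not depend on $x$.

Since $n=1$, (5) and the definition of $S_k$ show that, for $k\ge1$, $D_kP_k$ is comparable to the box with sides $e^{-\gamma_iL_k}$. Also $P_0$ is the unit cube. Consequently, for all $k\ge0$,
$$h_\omega P_k\subset KP_k\qquad(\omega\in2W_k).\tag{19}$$

**Nondivergence.** The map $(\omega,\xi)\mapsto A_{k+1}h_\omega u_\xi A_k^{-1}$ on $W_k\times P_k$ satisfies the hypothesis of (ND). In the cases already covered by the proof of Lemma 5, take $\omega=0$.

If $J=\emptyset$ and $1\notin I$, take $\xi=0$ and choose $i\in I$. In the coordinate of $h_\omega w$ indexed by $(I\setminus\{i\})\cup\{1\}$, the coefficient of $\omega_i$ is $\pm w_{I,\emptyset}$. This gives a supremum $\gg e^{(1-\gamma_1-O(\eta))L_k}|w|\ge|w|$.

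**The modified tree.** A node now also carries a parameter $\omega^k$, with $\omega^0=0$. Its lattice is $x_k=A_kh_{\omega^k}u_{\theta_k}x$. By (ND) and Fubini's theorem, there is $\omega\in W_k$ such that
$$\lambda_1(A_{k+1}h_\omega u_\xi A_k^{-1}x_k)\gg\lambda_1(x_k)$$
for at least half of the $\xi\in P_k$. Rounding the coordinates of $\omega(k+1)$ towards zero changes these lattices by a bounded matrix. So we may take $\omega\in\mathcal Z_k$.

Put $\omega^{k+1}=\omega^k+\omega$ for all children of the node. Replace the set of good $\xi$ by its image under $h_\omega$. The image has the same volume, and lies in $KP_k$ by (19). Choose $\Xi$ in this image as before, so that (13) holds.

For $\xi\in\Xi$, choose $q_{k+1}$ and $\zeta$ as in §4.4, using the lattice $y=A_{k+1}u_\xi h_{\omega^{k+1}}u_{\theta_k}x$. Put
$$\theta_{k+1}=\theta_k+h_{\omega^{k+1}}^{-1}(\xi+\zeta).$$
Then $x_{k+1}=u_{D_{k+1}\zeta}\,y$, and (12) holds.

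Each branch has a limit $(\omega^\infty,\theta)$ with $\omega^\infty\in\mathcal Z$. For $k\le l\le\infty$ we have $\omega^l-\omega^k\in2W_k$. By (19), the proof of (14) now gives
$$h_{\omega^k}(\theta-\theta_k)\in KP_k.$$
Moreover,
$$A_kh_{\omega^\infty}u_\theta x=h_{(\omega^\infty-\omega^k)(k)}\;u_{D_kh_{\omega^k}(\theta-\theta_k)}\;x_k.$$
So this lattice contains a vector satisfying (15). By §4.5, $h_{\omega^\infty}u_\theta x\in\mathrm{Div}_\psi$.

The matrix $h_{\omega^{k+1}}$ is bounded and is common to all children of a node. Hence (16) holds with $h_{\omega^{k+1}}(\theta-\theta')$ in place of $\theta-\theta'$. The rest of §4.6 is unchanged.

**Conclusion.** Let
$$Y=\{y\in X:h_\omega y\in\mathrm{Div}_\psi\text{ for some }\omega\in\mathcal Z\}.$$
We have shown that $\dim_H\{\theta:u_\theta x\in Y\}\ge m-\frac12-O(\varepsilon)$ for every $x$. By slicing, $\dim_HY\ge d^2-\frac32-O(\varepsilon)$.

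On the other hand, $Y$ is a locally Lipschitz image of $\mathcal Z\times\mathrm{Div}_\psi$. Therefore
$$\dim_HY\le\dim_H\mathrm{Div}_\psi+\overline{\dim}_B\,\mathcal Z\le\dim_H\mathrm{Div}_\psi+O(\varepsilon).$$
Letting $\varepsilon\to0$ completes the proof of Theorem B. ∎
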